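\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\phi}{\varphi}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sa}{\mathfrak a}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\HH}{\mathbb H}
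\newcommand{\dG}{d\Gamma}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Inelastic Collisions and the Gross-Pitaevskii Equation\\ with Complex Scattering Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ bosons with finitely many internal levels in the Gross-Pitaevskii scaling, subject to a time dependent external field. Collisions may change the levels and release energy. The system is closed and its evolution is unitary. We prove that the condensate obeys the dissipative Gross-Pitaevskii equation, whose coupling constant is the complex scattering length, for as long as that equation has a smooth solution. In particular the condensate loses a macroscopic fraction of its particles according to the two-body loss law.

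We also determine the levels and momenta of the lost particles, and show that a bounded region contains only $O(1)$ particles outside the condensate. The interaction is any bounded, radially non-increasing matrix potential of finite range. No smallness, reservoir or Markov assumption is used.
\end{abstract}

\section{Introduction}

This paper is about a Bose condensate whose atoms are not in their lowest internal level. Two colliding atoms may then fall to lower levels, and the released energy throws both out of the trap. Our aim is to derive the resulting decay of the condensate from the Schr\"odinger equation.

The one-particle space is $\hh=L^2(\R^3;\C^m)$. The levels $e_0,\dots,e_{m-1}$ have energies $N^2E_\alpha$, with $E_0=0$ and $E_\alpha\neq0$ for $\alpha\geq1$. We write $E=\operatorname{diag}(E_\alpha)$ and study symmetric solutions of
\begin{equation}\label{schr}
i\partial_t\Psi_t=H_t\Psi_t,\qquad
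H_t=\sum_{j=1}^N\big(-\Delta+N^2E+A_t\big)_j+\sum_{i<j}N^2V\big(N(x_i-x_j)\big)_{ij}.
\end{equation}
Here $A_t$ is a trap of finite depth, and $V(x)$ is a Hermitian matrix acting on the levels of two particles. The factor $N^2$ in front of $E$ is dictated by the scaling: if lengths are measured in units of the range of the interaction, then $E$ and $V$ are fixed properties of the atoms.

We assume that initially almost all particles are in a state $\phi_0e_0$. We shall prove that at time $t$ the condensate wave function is $\phi_te_0$, where
\begin{equation}\label{GP}
i\partial_t\phi_t=(-\Delta+A_t)\phi_t+8\pi\sa|\phi_t|^2\phi_t,\qquad \sa\in\C,\quad\Im\sa\leq0 .
\end{equation}
The fraction of particles in the condensate converges to $\|\phi_t\|^2$, which obeys
\begin{equation}\label{loss}
\frac{d}{dt}\|\phi_t\|^2=-16\pi|\Im\sa|\int|\phi_t|^4 .
\end{equation}

The mechanism is the following. A collision takes two condensate particles to a pair of levels $\sigma=(\alpha,\beta)$, called a channel. What happens next depends on $E_\sigma=E_\alpha+E_\beta$.
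\begin{center}
\begin{tabular}{|l|c|c|c|}\hline
 & $E_\sigma>0$ & $E_\sigma=0$ & $E_\sigma<0$\\\hline
relative wave function & $e^{-cN|x|}/|x|$ & $1/|x|$ & $e^{icN|x|}/|x|$\\\hline
number of pairs & $O(1/N)$ & $O(1)$ & of order $Nt$\\\hline
\end{tabular}
\end{center}
The middle column is the familiar microscopic structure of a dilute gas. The pairs in the last column are real. They move with speed of order $N$, so at each moment only $O(1)$ of them are inside the cloud. Each has a chance of order $1/N$ to hit the condensate on its way out. Hence there are $O(1)$ secondary collisions, which a norm approximation of $\Psi_t$ cannot neglect. The sign of $\Im\sa$ expresses that the emitted waves are outgoing. That no incoming waves build up is part of what has to be proved.

For real $\sa$ and $m=1$, equation (\ref{GP}) was derived by Erd\H os, Schlein and Yau \cite{ESY} and, with time dependent fields, by Pickl \cite{P08,P15}. Rates of convergence are given in \cite{BOS,BS}, and a norm approximation in \cite{COS}. Spinor condensates and three-body forces are treated in \cite{MO} and \cite{TV}. In these works the condensate fraction stays equal to one, and the singular interaction is controlled by the energy. Both features are absent here: order $N$ particles leave the condensate, and the spectrum of $H_t$ extends down to order $-N^3$. In physics the law (\ref{loss}) is standard \cite{CGJT}. It is usually obtained from a Lindblad equation, after the reaction products have been formally eliminated \cite{Durr,BHL}. We know of no earlier rigorous derivation of (\ref{GP}) with $\Im\sa<0$ from (\ref{schr}).

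Like \cite{P08} we count bad particles and close a Gronwall estimate. We count them relative to a state that already contains the emitted pairs. The use of Weyl and Bogoliubov transformations for such a purpose goes back to \cite{Hepp,RS,GMM,BOS}. In place of the energy we use a positive commutator of the kind found by Lavine \cite{Lav}; see also \cite{GM}. There are two new steps. The first is a bound on collisions for the exact dynamics which is polynomial in the number of bad particles and uniform in $N$ (Section \ref{seccoll}). The second is a proof that incoming waves are absent, which makes the Gronwall estimate linear (Section \ref{secnumber}). It plays the role of the vacuum input condition of quantum optics \cite{GC}.

\section{Definition of the Scattering Length}

\begin{definition}
Let $\mathcal V$ be the set of bounded functions $V$ from $[0,\infty)$ to the Hermitian matrices on $\C^m\otimes\C^m$ which commute with the exchange of the two factors, vanish for $r\geq1$, and satisfy $V(r)\geq V(r')$ for $r\leq r'$. We write $V(x)=V(|x|)$.

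A channel $\sigma$ is \emph{open} if $E_\sigma<0$. We put $k_\sigma=\sqrt{-E_\sigma/2}$ for open channels and $k_\sigma=0$ otherwise. For $\Im\omega\geq0$ let $R_0(\omega)$ act in channel $\sigma$ as $(-2\Delta+E_\sigma-\omega-i0)^{-1}$. This is convolution with $e^{ik|x|}/(8\pi|x|)$, where $2k^2=\omega-E_\sigma$ and $\Re k,\Im k\geq0$.
\end{definition}

\begin{lemma}\label{invert}
Let $V\in\mathcal V$. The inverse $\mu(\omega)=(1+\sqrt VR_0(\omega)\sqrt V)^{-1}$ exists on $L^2(\R^3;\C^m\otimes\C^m)$ for all $\Im\omega\geq0$. It is norm continuous and tends to $1$ as $|\omega|\to\infty$.
\end{lemma}

The proof is in the Appendix. With $e_{00}=e_0\otimes e_0$ put
\[
\tau=\sqrt V\mu(0)\sqrt Ve_{00},\qquad f=e_{00}-R_0(0)\tau .
\]
Then $Vf=\tau$, so $f$ is the outgoing scattering state at zero energy. Both $f$ and $\tau$ are bounded, radial and symmetric under exchange. We write $\widehat\tau(k)=\int e^{-ikx}\tau(x)dx$.

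\begin{definition}
The scattering length and the amplitudes of the open channels are
\[
\sa=\frac1{8\pi}\widehat\tau_{00}(0),\qquad \sa_\sigma=\frac1{8\pi}\widehat\tau_\sigma(k)\quad\text{with }|k|=k_\sigma .
\]
\end{definition}

The number $\jb{\tau,f}=8\pi\overline{\sa}-\jb{\tau,R_0(0)\tau}$ is real. This gives the optical theorem
\begin{equation}\label{optical}
\Im\sa=-\sum_{\sigma\text{ open}}k_\sigma|\sa_\sigma|^2 .
\end{equation}

\section{Derivation of the Dissipative Gross-Pitaevskii Equation}

We identify a scalar function $\phi$ with $\phi e_0\in\hh$. Let $\mathcal S$ be the Schwartz space, $p=-i\nabla$ and $\jb x=(1+|x|^2)^{1/2}$. Let $\cF=\bigoplus_n\cF_n$ be the bosonic Fock space over $\hh$, with creation and annihilation operators $a^*,a$ and number operator $\cN$.

\begin{definition}\label{data}
Let $\|\phi_0\|=1$. A sequence of normalized $\Psi_0\in\cF_N$ is a \emph{condensate in $\phi_0$} if there is an $N$-independent vector $(\xi^{(j)})_{j\ge0}$ in the Fock space over $\{\phi_0\}^\perp\subset L^2(\R^3)e_0$ such that
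\[
\lim_{N\to\infty}\Big\|\Psi_0-\sum_{j=0}^N\frac{a^*(\phi_0)^{N-j}}{\sqrt{(N-j)!}}\,\xi^{(j)}\Big\|=0 .
\]
\end{definition}

In other words, the excitation vector of \cite{LNSS} converges. The simplest example is $\Psi_0=\phi_0^{\otimes N}$. No condition is put on the energy.

Let $\gamma_t$ be the one-particle density matrix of $\Psi_t$, with $\Tr\gamma_t=1$. Let $\varsigma_k$ be the uniform probability measure on the sphere of radius $k$, and define
\begin{equation}\label{halo}
\nu_{\alpha,t}=16\pi\Big(\int_0^t\!\!\int|\phi_s|^4\,dx\,ds\Big)\sum_{\beta:\ \sigma=(\alpha,\beta)\text{ open}}k_\sigma|\sa_\sigma|^2\,\varsigma_{k_\sigma}.
\end{equation}
By (\ref{loss}) and (\ref{optical}) the masses of these measures add up to $1-\|\phi_t\|^2$.

\begin{theorem}\label{main}
Let $V\in\mathcal V$, let $A\in C^\infty(\R;\mathcal S)$ be real, and let $T<\infty$. Let $\phi\in C^\infty([0,T];\mathcal S)$ solve (\ref{GP}) with $\|\phi_0\|=1$, and let $\Psi_0$ be a condensate in $\phi_0$. Then the following holds as $N\to\infty$, uniformly in $0\leq t\leq T$.
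\begin{enumerate}
\item $\big\|\gamma_t-|\phi_t\rangle\langle\phi_t|\big\|_\op\to0$. Thus the largest eigenvalue of $\gamma_t$ tends to $\|\phi_t\|^2$ and all others tend to zero.
\item Let $\chi$ be real, bounded and continuous, and let $O=\chi(p/N)|e_\alpha\rangle\langle e_\alpha|$. Then
\[
\Big\|\Big(\frac1N\sum_{j=1}^NO_j-\delta_{\alpha0}\|\phi_t\|^2\chi(0)-\int\chi\,d\nu_{\alpha,t}\Big)\Psi_t\Big\|\to0 .
\]
\item Let $\pi_t$ be the orthogonal projection onto $\C\phi_t$, and let $r<\infty$. The distributions in the state $\Psi_t$ of
\[
\frac1{\sqrt N}\Big(\sum_j(\pi_t)_j-N\|\phi_t\|^2\Big)\qquad\text{and}\qquad\sum_j\big((1-\pi_t)\one_{|x|\leq r}(1-\pi_t)\big)_j
\]
are tight.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The class $\mathcal V$ contains the spin exchange interactions $\sum_SV_S(r)P_S$, with exchange symmetric projections $P_S$ and non-increasing $V_S$ of any strength.

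Losses do occur. Take $m=2$, $E_1=-1$ and $V=\lambda\one_{r<1}(1+|e_{11}\rangle\langle e_{00}|+|e_{00}\rangle\langle e_{11}|)$. The Born series gives $\sa=\lambda/6+O(\lambda^2)$ and $\sa_{11}=\lambda(\sin1-\cos1)/2+O(\lambda^2)$. By analyticity and (\ref{optical}), $\Im\sa<0$ for all $\lambda>0$ outside a discrete set.

\item Equation (\ref{GP}) is locally well posed in $H^1$ and preserves $\mathcal S$. If $\Re\sa\geq0$, the solution is global and $T$ is arbitrary. Indeed, the damping lowers $\int|\nabla\phi|^2+4\pi\Re\sa\int|\phi|^4$, and it changes $\int A_t|\phi|^2$ by at most $\sup|A|$ times the lost mass. The theorem itself needs no sign condition on $\Re\sa$.

\item We obtain no rate in (a) and (b). The monotonicity of $V$ is needed for the commutator inequality (\ref{positive}), and we do not treat potentials with attractive wells.
\end{enumerate}
\end{remark}

\begin{notation}
Almost all objects depend on $N$ and $t$. Limits refer to $N\to\infty$, and ``bounded'' means uniformly in $N$ and $t\in[0,T]$. The norm of $L^2([0,T])$ with values in a Hilbert space is $\tn\cdot$. Constants $C$ may depend on the data of the theorem and on the parameters $\eps$ and $\xi^{\rm in}$ introduced below. They do not depend on $N$ or on the particle numbers $n$ and $M$. We write $\chi_R=\one_{|p|\leq R}$ and $\chi_R^\perp=1-\chi_R$. The letter $\Lambda$ denotes a unit cube in momentum space.

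Put $h=-\Delta+N^2E$, and let $v=N\sqrt V(N(x_1-x_2))$ act on $\hh\otimes\hh$. As a function of $x_1-x_2$ it satisfies
\begin{equation}\label{vnorm}
\|v\|_\infty\leq CN,\qquad\|v\|_{L^2}\leq CN^{-1/2}.
\end{equation}
We identify operators with their kernels and suppress level indices. We regard $a$ as the map $\xi\mapsto(a_x\xi)_x$ from $\cF$ to $\hh\otimes\cF$, and write $a^\dagger$ for $\xi\mapsto(a_x^*\xi)_x$. For an operator $Y$ defined on $\hh$,
\[
\|Ya\xi\|\leq\|Y\|_\op\|\cN^{1/2}\xi\|,\qquad\|Ya^\dagger\xi\|\leq\|Y\|_\HS\|(\cN+1)^{1/2}\xi\| .
\]
For $z\in\hh^{\otimes k}$ let $a^*(z)=\int z(x_1,\dots,x_k)a^*_{x_1}\cdots a^*_{x_k}$ and $a(z)=a^*(z)^*$. Finally put
\[
B=v\,(a\otimes a):\cF\to\hh\otimes\hh\otimes\cF,\qquad\HH=\dG(h)+\tfrac12B^*B .
\]
Then $H_t$ is the restriction of $\HH+\dG(A_t)$ to $\cF_N$. The projection onto $\cF_n$ is $P_n$, and $\xi_n=P_n\xi$.
\end{notation}

\section{Microscopic Structure and Emitted Pairs}

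A single kernel will describe both the short range correlations and the emitted pairs. Its source is switched on smoothly just before time zero, so fast that almost no pairs are present at time zero.

\begin{definition}\label{defK}
Fix a small $\eps>0$ and extend the solution $\phi$ to $[-\eps,T]$. Let $\theta$ be smooth, with $\theta=0$ on $(-\infty,-1]$ and $\theta=1$ on $[0,\infty)$. Put $t_\sigma=\eps/N$ for open channels and $t_\sigma=\eps$ otherwise. Define
\[
g_{t,\sigma}(x,y)=N^3\tau_\sigma(N(x-y))\,\theta(t/t_\sigma)\,\phi_t\big(\tfrac{x+y}2\big)^2,\qquad
K_t=-i\int_{-\infty}^te^{-i(t-s)(h_1+h_2)}g_s\,ds .
\]
For $t\geq0$ we have $g_t=v\beta_t$, where $\beta_t(x,y)=Nvf(N(x-y))\phi_t(\frac{x+y}2)^2$.

Let $K^R$ be equal to $K_\sigma\one_{||p|-Nk_\sigma|\leq R}$ in the open channels and to zero in the others.
\end{definition}

The kernel $K$ is symmetric and solves $i\dot K=(h_1+h_2)K+g$. The next lemma is proved in the Appendix.

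\begin{lemma}\label{kernel}
The following holds uniformly for $0\leq t\leq T$.
\begin{enumerate}
\item $\|K\|_\op+\|\dot K\|_\op\leq C$, $\|K\|_\HS\leq C\sqrt N$ and $\|\dot K\|_\HS\leq CN$. Moreover $\|K_0\|_\HS\leq C'\eps^{1/4}$ with $C'$ independent of $\eps$.
\item $\|K\chi_R^\perp\|_\op\leq CR^{-1/4}$. For fixed $R$ the set of all $K_t\chi_R$ is precompact in the Hilbert-Schmidt norm.
\item $\rho(x):=\int|K(x,y)|^2dy\leq C\jb x^{-2}$, so that $\|\jb x^{-1}K\|_\HS\leq C$. Also $\int_0^T\|\jb x^{-6}\dot K\|_\HS\,dt\leq C$.
\item For fixed $R\ge1$ and large $N$,
\[
\|\jb x^{-1}(K\chi_R^\perp-K^R)\|_\HS\leq\frac C{\sqrt R},\quad\|\jb x^{-1}[p,K^R]\|_\HS\leq C,\quad\sup_\Lambda\|\jb x^{-2}K^R\one_\Lambda(p)\|_\HS\leq\frac CN .
\]
\item $\|v(N\phi_t\otimes\phi_t+K_t)-\beta_t\|\leq C(1+Nt)^{-1/2}$.
\item For $O$ as in Theorem \ref{main} (b), $N^{-1}\Tr(OKK^*)\to\int\chi\,d\nu_{\alpha,t}$.
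\end{enumerate}
\end{lemma}

\subsection{The generator of the fluctuations}

The interaction admixes a little of the other levels to the condensate. We therefore put
\[
\widetilde\phi_t=\phi_te_0-N^{-2}|\phi_t|^2\phi_t\sum_{\alpha\geq1}E_\alpha^{-1}\widehat\tau_{\alpha0}(0)\,e_\alpha .
\]
With $W(\psi)=e^{a^*(\psi)-a(\psi)}$ and $S_t=\frac12(a^*(K_t)-a(K_t))$ we define $U_t=W(\sqrt N\widetilde\phi_t)e^{S_t}$. Then $U^*aU=\sqrt N\widetilde\phi+b$, where
\[
b=\ch a+\sh a^\dagger,\qquad\ch=\sum_{j\ge0}\frac{(K\overline K)^j}{(2j)!},\qquad\sh=\sum_{j\ge0}\frac{(K\overline K)^jK}{(2j+1)!}.
\]
Collisions between a fluctuation and the condensate are described by
\[
J\psi=\sqrt N\,v(\psi\otimes\phi_t+\phi_t\otimes\psi),\qquad D=Jb=D_-+D_+,\qquad D_-=J\ch a,\quad D_+=J\sh a^\dagger .
\]
By (\ref{vnorm}), $J\jb x^\ell$ and $\dot J\jb x^\ell$ are bounded for every $\ell$. Lemma \ref{kernel} then gives
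\begin{equation}\label{Dbound}
\|J\ch\|_\op+\|J\sh\|_\HS\leq C .
\end{equation}

By a \emph{word} we mean a product $K^\#\cdots K^\#\,O\,K^\#\cdots K^\#$. Here each $K^\#$ is $K$ or $\overline K$, and $O$ is one of $A_t$, $J^*J$, $g_t$ or their complex conjugates. For these $O$ the operators $\jb x^\ell O\jb x^\ell$ and their time derivatives are bounded. Hence a word with $j$ factors $K^\#$ has operator norm at most $C^{j+1}$. If $j\geq1$, the same bound holds for its Hilbert-Schmidt norm.

\begin{lemma}\label{generator}
There are real numbers $\lambda_t,\lambda_t'$ of modulus at most $CN^2$ such that
\begin{gather*}
U^*(\HH+\dG(A_t))U-iU^*\dot U=L+\cR+\lambda_t,\qquad\|(iU^*\dot U-\lambda'_t)\xi\|\leq CN\|(\cN+1)\xi\|,\\
L=\HH+\tfrac12(B^*D+D^*B)+Q,\qquad\cR=\tfrac12(B^*\cE+\cE^*B)+\cR',
\end{gather*}
with the following properties.
\begin{enumerate}
\item $Q=\dG(q_1)+a^*(q_2)+a(q_2)$. The kernels $q_1,q_2$ are series of words with factorially decreasing coefficients, and each word in $q_2$ contains a factor $K^\#$. In particular $\|q_1\|_\op+\|q_2\|_\HS\leq C$.
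\item $\cE$ and $\cR'$ change the particle number by at most four, and
\[
\|\cE\xi\|+\|\cR'\xi\|\leq C(1+Nt)^{-1/2}\|(\cN+1)^2\xi\| .
\]
\item $\int_0^T\|\dot L\one_{\cN\leq M}\|_\op\,dt\leq CM^2N$ for $M\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute on vectors with finitely many particles in the domain of $\dG(h)$. Since $\widetilde\phi_t$ and $K_t$ are in $H^2$, $U_t$ maps these vectors into the domain of $\HH$. With $\cG=\frac12(a^*(g)+a(g))$ we complete the square:
\begin{equation}\label{square}
\tfrac12B^*B=\cG+\tfrac12(B-\beta)^*(B-\beta)-\tfrac12\|\beta\|^2 .
\end{equation}

Conjugating $\dG(h+A_t)+\cG-i\partial_t$ by the Weyl operator adds a constant and the term $\sqrt N(a^*(r)+a(r))$, where
\[
r=(h+A_t-i\partial_t)\widetilde\phi+g\overline{\widetilde\phi}.
\]
By Taylor's formula, $g\overline{\widetilde\phi}=|\phi|^2\phi\sum_{\alpha\geq0}\widehat\tau_{\alpha0}(0)e_\alpha+O(1/N)$ in $\hh$. The term $\alpha=0$ is cancelled by (\ref{GP}) and the others by $N^2E\widetilde\phi$. So $\|r\|\leq C/N$, and we put the linear term into $\cR'$.

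The equation for $K$ says that $[\dG(h),S]-i\dot S=-\cG$. Therefore
\[
e^{-S}(\dG(h)+\cG)e^S-ie^{-S}\partial_te^S=\dG(h)+e^{-S}\cG e^S-\int_0^1e^{-uS}\cG e^{uS}du .
\]
In the last two terms the contributions without a factor $K^\#$ cancel. Let $Q$ be the normal ordered form of these two terms plus $e^{-S}\dG(A_t)e^S+\frac12D^*D$. This gives (a).

For the square in (\ref{square}) we write $U^*BU-\beta=B+D+\cE$, where
\[
\cE=\big[v(N\widetilde\phi\otimes\widetilde\phi+\sh)-\beta\big]+\sqrt Nv\big((\widetilde\phi-\phi)\otimes b+b\otimes(\widetilde\phi-\phi)\big)+v\big(b\otimes b-a\otimes a-\sh\big).
\]
We have $|(\sh-K)(x,y)|\leq C\sqrt{\rho(x)\rho(y)}$, and $\rho$ is bounded in $L^2\cap L^\infty$. By (\ref{vnorm}) and Lemma \ref{kernel} (e), the first term is at most $C(1+Nt)^{-1/2}$. The second is $O(N^{-2})(\cN+1)^{1/2}$. For the third, put $b'=b-a$. Then $\|b'_x\xi\|\leq C\sqrt{\rho(x)}\|(\cN+1)^{1/2}\xi\|$ and
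\[
b_xb_y-a_xa_y-\sh(x,y)=b'_xa_y+b'_ya_x+b'_xb'_y .
\]
By (\ref{vnorm}) the third term is $O(N^{-1/2})(\cN+1)$. Adding $\frac12(D^*\cE+\cE^*D+\cE^*\cE)$ to $\cR'$ proves (b).

All constants that we dropped are bounded by $C(N+\|g\|_\HS\|K\|_\HS)\leq CN^2$. The operator $U^*\dot U$ consists of a constant $O(N)$, a linear term with coefficients $O(\sqrt N)$, and $\int_0^1e^{-uS}\dot Se^{uS}du$. Its bound follows by normal ordering from Lemma \ref{kernel} (a).

Finally, $\|\dot q_1\|_\op+\|\dot q_2\|_\HS\leq CN$, and
\[
\|\partial_t(J\ch)\|_\op+\|\partial_t(J\sh)\|_\HS\leq C\big(1+\|\jb x^{-6}\dot K\|_\HS\big).
\]
Together with $\|B\xi\|\leq CN\|\cN\xi\|$ and Lemma \ref{kernel} (c), this gives (c).
\end{proof}

The next lemma lets us work with a fixed particle number.

\begin{lemma}\label{project}
$\|P_NU_t\xi\|\leq CN^{-1/4}\|(\cN+1)\xi\|$. The same holds for $W(\sqrt N\phi_0)$ in place of $U_t$, with a universal constant.
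\end{lemma}

\begin{proof}
Let $\Phi=U_t\xi$ and $Y_\vartheta=a(\widetilde\phi)-e^{i\vartheta}\sqrt N\|\widetilde\phi\|^2$. The operator $U^*Y_0U$ is linear in $a,a^*$ with bounded coefficients, and $Y_\vartheta e^{i\vartheta\cN}=e^{i\vartheta(\cN+1)}Y_0$. Insert the number $(Y_0-Y_\vartheta)^2$ into $\jb{\Phi,e^{i\vartheta\cN}\Phi}$, expand it, and let $Y_0$ act to the left. Since $\|\widetilde\phi\|$ is bounded below by (\ref{loss}), we get for $|\vartheta|\leq\pi$
\[
|\jb{\Phi,e^{i\vartheta\cN}\Phi}|\leq C\min\{1,(N\vartheta^2)^{-1}\}\,\|(\cN+1)\xi\|^2 .
\]
Now use $P_N=\frac1{2\pi}\int_{-\pi}^\pi e^{i\vartheta(\cN-N)}d\vartheta$.
\end{proof}

\section{Control of the Collisions}\label{seccoll}

The operator $B$ has norm of order $N$. We show that along solutions it is bounded after integration in time.

\begin{lemma}\label{morawetz}
Let $u:[0,T]\to\cF_n$ be a strong solution of $i\dot u=\HH u+F+B^*G$. Assume that for each $t$ there is a real $\lambda$ with $|\lambda|\leq CN^2$ and $\|u\|+N^{-1}\|(\HH-\lambda)u\|\leq X$. Then
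\[
\tn{Bu}^2\leq C(n+1)^C\big(X^2+X\tn F+\tn G^2\big).
\]
\end{lemma}

\begin{proof}
We may assume $n\geq2$. On $\R^{3n}$ define
\[
\Theta=N^{-2}\sum_{i<j}\jb{N(x_i-x_j)},\qquad\cM=-i\big(\nabla\Theta\cdot\nabla+\tfrac12\Delta\Theta\big),\qquad w_{ij}=N\jb{N(x_i-x_j)}^{-7/2}.
\]
The function $\Theta$ is convex, and $-\Delta^2\jb x=15\jb x^{-7}$ on $\R^3$. Hence
\[
i[-\Delta,\cM]=2p\cdot(\nabla^2\Theta)p-\tfrac12\Delta^2\Theta\geq30\sum_{i<j}w_{ij}^2 .
\]
The internal energies commute with $\cM$. Compare $\nabla\Theta$ at a point and at the point with $x_i,x_j$ exchanged. Convexity and symmetry give $(x_i-x_j)\cdot(\nabla_i\Theta-\nabla_j\Theta)\geq0$. For smooth $V$ we have $V'\leq0$, so the commutator $-\nabla\Theta\cdot\nabla v_{ij}^2$ of each pair potential is non-negative. Thus
\begin{equation}\label{positive}
2\Im\jb{\cM u,\HH u}\geq30\sum_{i<j}\|w_{ij}u\|^2,\qquad u\in H^2 .
\end{equation}
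This extends to all $V\in\mathcal V$ by mollification in $r$ and dominated convergence.

Let $w$ be $1$ or $w_{ij}$, so that $|\nabla w|\leq CNw$. The operators $-\Delta$ and $\HH-\lambda$ differ by a multiplication operator of norm at most $Cn^2N^2$. Integrating by parts in $\jb{w^2u,-\Delta u}$ we find
\[
\|w\nabla u\|\leq CnN\|wu\|+CN^{-1}\|w(\HH-\lambda)u\| .
\]
Since $N|\nabla\Theta|+|\Delta\Theta|\leq Cn^2$ and $w_{ij}\leq N$, it follows that
\[
\|\cM u\|\leq Cn^3X,\qquad\|w_{ij}\cM u\|\leq Cn^3(\|w_{ij}u\|+X).
\]
Also $\|B\psi\|^2\leq C\sum\|w_{ij}\psi\|^2$ for all $\psi\in\cF_n$. Put $Y^2=\sum\tn{w_{ij}u}^2$ and integrate
\[
\frac d{dt}\jb{u,\cM u}=2\Im\big(\jb{\cM u,\HH u}+\jb{\cM u,F}+\jb{B\cM u,G}\big).
\]
We obtain $Y^2\leq Cn^C(X^2+X\tn F+(Y+X)\tn G)$, and the lemma follows.
\end{proof}

In the applications $F$ contains $B$ acting on neighbouring sectors. It is therefore important that $\tn F$ enters only to the first power.

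\begin{lemma}\label{exact}
Let $\Phi_t\in\cF_N$ solve (\ref{schr}). Assume $\|\Phi_s\|+N^{-1}\|(H_s-\lambda)\Phi_s\|\leq X$ for some $s\in[0,T]$ and some real $\lambda$ with $|\lambda|\leq CN^2$. Put
\[
\zeta(t)=(2\pi N)^{1/4}e^{i\int_0^t\lambda_{t'}dt'}U_t^*\Phi_t .
\]
Then $\sup_t\|\zeta_n\|+\tn{B\zeta_n}\leq C(n+1)^CX$ for all $n$.
\end{lemma}

\begin{proof}
As $\|\dot H_t\|_\op\leq CN$, the assumption holds at all times with $CX$ in place of $X$. The adjoint of Lemma \ref{project} gives $\|\zeta_n\|\leq C(n+1)X$. Applying it also to $(H_t-\lambda)\Phi_t$ and using Lemma \ref{generator}, we get
\[
\|(\HH+\lambda_t+\lambda_t'-\lambda)\zeta_n\|\leq C(n+1)^CNX .
\]
Put $Y_n=\tn{B\zeta_n}$. In the sector $\cF_n$, the equation $i\dot\zeta=(L+\cR)\zeta$ has the form required in Lemma \ref{morawetz}, with
\[
\tn G\leq C(n+1)^CX,\qquad\tn F\leq C(n+1)^C\big(X+\max_{l\leq n+6}Y_l\big).
\]
So there is a fixed $c\geq2$ such that $Y_n^2\leq C(n+1)^cX(X+\max_{l\leq n+6}Y_l)$. The number $y=\sup_nY_n/((n+1)^cX)$ is finite, because $Y_n\leq CN(n+1)^2X$. It satisfies $y^2\leq C(1+y)$, so $y\leq C$.
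\end{proof}

\subsection{The truncated dynamics}

Fix an $N$-independent vector $\xi^{\rm in}\in\cF$ with finitely many particles, all in level $0$, and with Schwartz components. For large $M$ put $L^M=\one_{\cN\leq M}L\one_{\cN\leq M}$. From now on $\xi=\xi^M(t)$ denotes the solution of
\[
i\dot\xi=L^M\xi,\qquad\xi(0)=\xi^{\rm in}.
\]
We have $\|L^M\xi^{\rm in}\|\leq CN$ at $t=0$, and $\frac d{dt}\|L^M\xi\|\leq\|\dot L^M\xi\|$. Lemma \ref{generator} (c) therefore gives the first of the bounds
\begin{equation}\label{truncated}
\sup_t\|\HH\xi\|\leq CM^CN,\qquad\tn{B\xi}\leq CM^C .
\end{equation}
The second follows because Lemma \ref{morawetz} yields $\tn{B\xi}^2\leq CM^C(1+\tn{B\xi})$.

We shall also use that fast particles spend little time in the cloud.

\begin{lemma}\label{smoothing}
Fix $n$. Let $u:[0,T]\to\hh^{\otimes n}$ be bounded and solve $(i\partial_t-\sum_jh_j)u=F+\sum_{i<j}v_{ij}G_{ij}$, with $\tn F$ and $\tn{G_{ij}}$ bounded. Then $\tn{\jb{x_j}^{-1}\chi_R^\perp(p_j)u}=O(R^{-1/4})$, uniformly in $N$.
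\end{lemma}

\begin{proof}
The Kato-Yajima estimates \cite{KY} say that $|x|^{-1}e^{it\Delta}$ and $\jb x^{-1}|p|^{1/2}e^{it\Delta}$ are bounded from $L^2(\R^3)$ to $L^2(\R\times\R^3)$. Cut $[0,T]$ into $l$ intervals which carry equal parts of $\int(\|F\|+\sum\|G_{ij}\|^2)dt$. Since $|v(x)|\leq C/|x|$, the dual of the first estimate shows that on each interval $u$ is within $O(l^{-1/2})$ of a free solution. By the second estimate the norm in question is $O(l^{1/2}R^{-1/2}+l^{-1/2})$. Take $l\approx\sqrt R$.
\end{proof}

\section{Control of the Number of Fluctuations}\label{secnumber}

The singular part of the growth of $\cN$ is given by $\jb{B\xi,D_\pm\xi_n}$. The bound (\ref{truncated}) is polynomial in $M$, whereas a Gronwall estimate needs a bound linear in $n$. We obtain it by showing that, in this scalar product, $B\xi$ is only the instantaneous two-body response to $D\xi$.

In this section $M$ is fixed. Bounded quantities and the symbols $O(\cdot)$ and $o(1)$ may depend on $M$ and on the sources defined next. Constants called $C$ do not.

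\subsection{Incoming waves}

\begin{definition}
Let $k\in\{2,3\}$. A \emph{$k$-source} is a bounded family $u:[0,T]\to\hh^{\otimes k}$, continuously differentiable for each $N$, with the following properties.
\begin{enumerate}
\item It is symmetric in the first two variables.
\item On its Fourier support $|p_1+\dots+p_k|\leq P$, with $P$ independent of $N$.
\item If $k=3$, then on its Fourier support $p_3$ lies in a time independent set $\Sigma$ of volume $O(N^2)$, and $\sup_{t,\Lambda}\|\one_\Lambda(p_3)u\|\to0$.
\end{enumerate}
The \emph{incoming wave} of $u$ on $I=[t_0,t_1]\subset[0,T]$ is the solution $z$ of
\[
i\dot z=\Big(\sum_{j\leq k}h_j+v^2\Big)z+\one_I\,vu,\qquad z(s)=0\text{ for }s\geq t_1 .
\]
Here $v=v_{12}$. We write $\|z\|_{(j)}$ for the operator norm of $z$, viewed as a kernel between $x_j$ and the remaining variables.
\end{definition}

\begin{lemma}\label{wave}
\begin{enumerate}
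\item $\sup_s\|z\|^2+\tn{vz}^2\leq C\int_I\|u\|^2$. This also holds if $u$ takes values in $\hh^{\otimes k}\otimes\cF$. Moreover $vz\to0$ in $L^2([0,t_0])$.
\item For all $j$ and $R$, the norms $\|\chi_R(p_j)z\|$, $\|z\|_{(j)}$ and $\|K^\#_jz\|$ tend to zero uniformly in $s$. Also $\tn{\jb{x_j}^{-1}z}\to0$.
\item $\sup_{s,y}\big\||v(x_j-y)|\,z\big\|\to0$ for all $j$. If $k=3$, then $\tn{v_{13}z}=\tn{v_{23}z}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=\one_Iu+vz$ and $H^0=\sum_jh_j$. Then
\begin{equation}\label{duhamel}
z(s)=i\int_s^{t_1}e^{i(t-s)H^0}vy(t)\,dt .
\end{equation}

(a) The free motions of $\frac12(x_1+x_2)$ and of the third particle commute with $v$. We remove them by a time dependent unitary. We then take the Fourier-Laplace transform in time with $\Im\omega<0$. Up to the dilation of $x_1-x_2$ by $N$, equation (\ref{duhamel}) becomes
\[
\widehat y(\omega)=\mu(\overline\omega/N^2)^*\,\widehat{\one_Iu}(\omega).
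\]
Lemma \ref{invert} and Plancherel's theorem bound $\tn{vz}$. The bound on $\|z\|$ follows from $|\frac d{ds}\|z\|^2|\leq2\|vz\|\,\|\one_Iu\|$. An extra tensor factor does not affect these steps.

On the real line $\mu-1$ is continuous and vanishes at infinity. It is therefore a uniform limit of Fourier transforms of integrable, compactly supported, operator valued functions. Replace $\mu-1$ by such an approximation. This changes $vz$ arbitrarily little in $L^2$, and turns it into a bounded function supported within distance $O(N^{-2})$ of $I$. The last claim follows.

(b) By (\ref{vnorm}) and Bernstein's inequality, $\|\one_\Lambda(p_j)v\|_\op\leq CN^{-1/2}$ for $j=1,2$. So (\ref{duhamel}) gives
\begin{equation}\label{spread}
\sup_{s,\Lambda}\|\one_\Lambda(p_j)z\|\to0 .
\end{equation}
For $j=3$ this follows from (a) applied to $\one_\Lambda(p_3)u$. In particular $\chi_R(p_j)z\to0$.

Decompose $z=\sum_\Lambda\one_\Lambda(p_j)z$ along a tiling by unit cubes. Since the total momentum is bounded, the Fourier supports of the pieces in the remaining variables have bounded overlap. Hence $\|z\|_{(j)}$ is at most a constant times (\ref{spread}). The last two claims follow by splitting $1=\chi_R+\chi_R^\perp$ and using Lemma \ref{kernel} (b) and Lemma \ref{smoothing}.

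(c) Use $x_j$ and the differences $x_l-x_j$ as coordinates. The momentum conjugate to $x_j$ is then the total momentum. So Bernstein's inequality bounds the first norm by $O(N^{-1/2})$.

For the second claim let $\one_{ij}$ be the indicator function of $|x_i-x_j|\leq1/N$. We claim that
\[
\|\one_{13}\,e^{itH^0}\one_\Sigma(p_3)\one_{12}\|_\op=O\big(\min\{N^{-1/2},(N^2|t|)^{-3/2}\}\big).
\]
The first bound is Bernstein's inequality for $\one_{13}\one_\Sigma(p_3)$. For the second we argue as in \cite{IO}. Move the evolution of particle $2$ to the left, and that of particle $3$, together with $\one_\Sigma$, to the right. For fixed $x_2,x_3$ the remaining operator $\one_{13}e^{-it\Delta_1}\one_{12}$ has Hilbert-Schmidt norm at most $CN^{-3}|t|^{-3/2}$.

Now $y=\one_\Sigma(p_3)y$ and $|v_{ij}|\leq CN\one_{ij}$. So (\ref{duhamel}) and Young's inequality give $\tn{v_{13}z}=O(N^{-1/6})$.
\end{proof}

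For $y\in\hh^{\otimes k}$ define $y^\sharp:\cF\to\hh\otimes\hh\otimes\cF$ by
\[
y^\sharp\eta=y\otimes\eta\quad(k=2),\qquad(y^\sharp\eta)(x_1,x_2)=a^*(y(x_1,x_2,\cdot))\eta\quad(k=3).
\]
In both cases $a^*(vy)=B^*y^\sharp$.

\begin{lemma}\label{commutator}
Let $Z=a(z)$ and $\cC=[L,Z^*]-i\dot Z^*$. Let $\eta(s)$ be a bounded family with at most $M$ particles and with $\tn{B\eta}$ bounded. Then, in $L^1([0,T])$,
\[
\jb{\xi,\cC\eta}=-\one_I\jb{B\xi,u^\sharp\eta}+\jb{D\xi,(vz)^\sharp\eta}+o(1).
\]
\end{lemma}

\begin{proof}
By (\ref{truncated}) we may drop from $\cC\eta$ every term $F+B^*G$ with $\tn F+\tn G\to0$. The commutator is the sum of all contractions of annihilation operators in $L$ with variables of $z$. We go through them.

In $[B,Z^*]$, the contractions with the variables $1$ and $2$ give $2(vz)^\sharp$. All other double contractions, and all single contractions, vanish in the limit by Lemma \ref{wave} (c). Hence, up to terms we may drop,
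\[
\tfrac12(B^*+D^*)[B,Z^*]\eta=a^*(v^2z)\eta+D^*(vz)^\sharp\eta .
\]
On the other hand, $[\dG(h),Z^*]-i\dot Z^*=-a^*(v^2z)-\one_IB^*u^\sharp$. The sum of these expressions gives the two main terms. It remains to discard $B^*[D,Z^*]\eta$, $[D^*,Z^*]B\eta$ and $[Q,Z^*]\eta$.

In $[D,Z^*]$ and $[\dG(q_1),Z^*]$, the operators $J\ch$ and $q_1$ act on one variable of $z$. Both are sums of bounded operators multiplied on the right by $\jb x^{-1}$ or $K^\#$. These terms vanish by Lemma \ref{wave} (b).

In $[D^*,Z^*]$ and $[a(q_2),Z^*]$, the Hilbert-Schmidt kernels $J\sh$ and $q_2$ are contracted with $z$. Suppose some variable of $z$ remains uncontracted. Since $k\leq3$, either exactly one variable is contracted or exactly one is not. The resulting kernel then has Hilbert-Schmidt norm at most $C\max_j\|z\|_{(j)}$, which tends to zero. Here we also use that $\tn{B\eta}$ is bounded.

The only term left is $\jb{q_2,z}$ for $k=2$. Every word in $q_2$ is the product of a bounded family of Hilbert-Schmidt operators and a factor $K^\#$ or $\jb x^{-1}$ at one end. Move this factor onto $z$ and use Lemma \ref{wave} (b) once more.
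\end{proof}

Call a bounded family $\eta(s)$ with at most $M$ particles \emph{tame} if $(i\partial_s-\dG(h))\eta=F+B^*G$, where $\tn F$, $\tn G$ and $\tn{B\eta}$ are bounded. By (\ref{truncated}) each $\xi_n$ is tame. The scalar product of two tame families has bounded total variation in time.

\begin{lemma}\label{markov}
Let $u$ be a $k$-source, and let $\eta$ be tame with at most $M-k$ particles. Divide $[0,t]$ into intervals $I$ of length $\delta$, and let $z^I$ be the corresponding incoming waves. Then
\[
\int_0^t\jb{B\xi,u^\sharp\eta}\,ds=\sum_I\int_I\jb{D\xi,(vz^I)^\sharp\eta}\,ds+O(\sqrt\delta)+o(1),
\]
where $o(1)$ refers to $N\to\infty$ at fixed $\delta$.
\end{lemma}

\begin{proof}
Fix $I=[t_0,t_1]$. Since $Z\one_{\cN\leq M}=\one_{\cN\leq M-k}Z$, we have
\begin{equation}\label{Zxi}
(i\partial_s-L^{M-k})Z\xi=\one_{\cN\leq M-k}\,\cC^*\xi .
\end{equation}

We first show that the incoming wave is empty at time $t_0$. By (\ref{Zxi}), $|\frac d{ds}\|Z\xi\|^2|\leq2|\jb{\xi,\cC Z\xi}|$. Lemma \ref{commutator} applies to the family $Z\xi$, because $B$ commutes with $Z$. On $[0,t_0]$ its first main term is zero, and its second tends to zero by Lemma \ref{wave} (a). At time zero, $Z\xi^{\rm in}\to0$ because $\xi^{\rm in}$ is fixed and $\chi_R(p_1)z\to0$. Hence
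\[
Z(t_0)\xi(t_0)\to0 .
\]

Since $\eta$ is tame, we can write $(i\partial_s-L^{M-k})\eta=F+B^*G$ with $\tn F$ and $\tn G$ bounded. By (\ref{Zxi}),
\[
-i\frac d{ds}\jb{Z\xi,\eta}=\jb{\xi,\cC\eta}-\jb{Z\xi,F}-\jb{ZB\xi,G}.
\]
Integrate over $I$. The boundary term at $t_1$ is zero, and the one at $t_0$ is $o(1)$. As $\|z\|=O(\sqrt\delta)$, the last two terms contribute $O(\sqrt\delta)\int_I(\|F\|+\|B\xi\|\,\|G\|)$. Apply Lemma \ref{commutator} to the first term and sum over $I$.
\end{proof}

\subsection{The Gronwall estimate}

\begin{proposition}\label{flux}
For all $n\leq M$ and $t\leq T$,
\[
\Big|\int_0^t\jb{B\xi,D_\pm\xi_n}\,ds\Big|\leq C(n+1)\int_0^t\sum_{|l-n|\leq2}\|\xi_l\|^2ds+o(1),
\]
with $C$ independent of $M$.
\end{proposition}

\begin{proof}
We may assume $n+1\leq M$ for $D_-$ and $n+3\leq M$ for $D_+$, since otherwise the left side is zero. By (\ref{truncated}) we may change $D_\pm\xi_n$ by terms whose norm $\tn\cdot$ is arbitrarily small for large $N$.

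\emph{Step 1: reduction to sources.} First choose $R$ large. By Lemma \ref{smoothing} and Lemma \ref{kernel} (b), we may replace $J\ch$ by $J\ch\chi_R$. By Lemma \ref{kernel} (b), (c) and (d),
\[
\|J\sh\chi_R^\perp-JK^R\|_\HS\leq CR^{-1/4}.
\]
So we may replace $J\sh$ by $J\sh\chi_R+JK^R$. The term $JK^R$ describes the secondary collisions.

Let $f_1,f_2,\dots$ be the basis of $\hh$ formed by the real Hermite functions in each level. Let $\alpha_j$ be the level of $f_j$, and let $\Pi$ project onto the first $d$ basis vectors. The operator $\jb x^{-1}\chi_R$ is compact, and the operators $K\chi_R$ form a precompact set. Hence
\[
\|J\ch\chi_R(1-\Pi)\|_\op+\|J\sh\chi_R(1-\Pi)\|_\HS\to0\qquad(d\to\infty),
\]
uniformly in $N$ and $t$. So we may insert $\Pi$ to the right of $\chi_R$.

Finally we cut off the total momentum of the vectors $J\ch\chi_Rf_j$ and $J\sh\chi_Rf_j$ and of the kernel $JK^R$ at a large value $P$. The error is uniformly small. Indeed, $(p_1+p_2)J-Jp$ is the operator $J$ with $p\phi_t$ in place of $\phi_t$. For the vectors we use in addition that $\|\chi_{R'}^\perp K\|_\op\to0$ as $R'\to\infty$, and for the kernel we use Lemma \ref{kernel} (d).

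After these changes, $D_-\xi_n$ has the form $\sum_{j\leq d}u_j\otimes\eta_j$, and $D_+\xi_n$ has the form $\sum_{j\leq d}u_j\otimes\eta_j+u_0^\sharp\xi_n$. Here
\[
\eta_j=e^{iN^2E_{\alpha_j}s}a(f_j)\xi_n\quad\text{for }D_-,\qquad\eta_j=e^{-iN^2E_{\alpha_j}s}a^*(f_j)\xi_n\quad\text{for }D_+,
\]
and the opposite phases are included in $u_j$. The $u_j$ with $j\geq1$ are $2$-sources. By Lemma \ref{kernel} (d), $u_0$ is a $3$-source. The $\eta_j$ are tame, because the phases cancel the internal energies and $[B,a^*(f_j)]=O(N^{-1/2})$ by (\ref{vnorm}). Since we have only inserted projections, (\ref{Dbound}) and Lemma \ref{kernel} (c) give
\begin{equation}\label{size}
\Big\|\sum_{j\geq1}u_j\otimes\eta_j\Big\|^2\leq C(n+1)\|\xi_n\|^2,\qquad\|u_0\|\leq C .
\end{equation}

\emph{Step 2: the two-body response.} Apply Lemma \ref{markov} to each term. On $I=[t_0,t_1]$ we use Lemma \ref{wave} (a) for the source $\sum_ju_j\otimes\eta_j(t_0)$. Both sides of that estimate depend on the $\eta_j$ only through their scalar products. Restoring the time dependence of these products costs $O(\delta)$ times their variation on $I$. With (\ref{size}) we obtain
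\[
\sum_I\int_I\Big\|\sum_{j\geq1}vz_j^I\otimes\eta_j\Big\|^2ds\leq C(n+1)\int_0^t\|\xi_n\|^2ds+O(\delta).
\]
The same argument gives the same bound for $\|(vz_0^I)^\sharp\xi_n\|^2\leq(n+1)\|vz^I_0\|^2\|\xi_n\|^2$.

All these vectors lie in $\hh\otimes\hh\otimes\cF_{n\pm1}$. By (\ref{Dbound}), the component of $D\xi$ in that space has squared norm at most $C(n+1)\sum_{|l-n|\leq2}\|\xi_l\|^2$. Use the Cauchy-Schwarz inequality and let first $N\to\infty$, then $\delta\to0$. Finally let the errors of Step 1 tend to zero.
\end{proof}

\begin{corollary}\label{moments}
For every $r\in\mathbb N$ there is a constant $C_r$, independent of $M$, such that
\[
\limsup_{N\to\infty}\ \sup_{t\leq T}\ \jb{\xi,(\cN+1)^r\xi}\leq C_r .
\]
\end{corollary}

\begin{proof}
Call the expectation $m(t)$. Its derivative is
\[
\sum_n\Big[\big((n+2)^r-(n+1)^r\big)\Im\jb{B\xi,D_-\xi_n}+\big((n+4)^r-(n+1)^r\big)\Im\jb{B\xi,D_+\xi_n}\Big]
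\]
plus a contribution of $Q$, which is at most $C_rm(t)$. By (\ref{truncated}) the functions $m$ are equicontinuous. By Proposition \ref{flux}, every uniform limit point satisfies $m(t)\leq m(0)+C_r\int_0^tm$. Gronwall's lemma finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Norm approximation}

We compare $\Psi_t$ with
\[
\Psi^M_t=(2\pi N)^{1/4}e^{-i\int_0^t\lambda_sds}\,P_NU_t\,\xi^M(t).
\]

\begin{proposition}\label{norm}
For every $\gamma>0$ one can choose $\xi^{\rm in}$, $\eps$ and $M$ such that
\[
\limsup_{N\to\infty}\ \sup_{t\leq T}\|\Psi_t-\Psi_t^M\|\leq\gamma .
\]
\end{proposition}

\begin{proof}
Choose $\xi^{\rm in}$ within $\gamma/3$ of the vector in Definition \ref{data}, and such that $a(\phi_0)\xi^{\rm in}=0$. By Stirling's formula,
\[
\limsup_{N\to\infty}\big\|\Psi_0-(2\pi N)^{1/4}P_NW(\sqrt N\phi_0)\xi^{\rm in}\big\|\leq\gamma/3 .
\]
We have $\sqrt N\|\widetilde\phi_0-\phi_0\|\to0$ and $\|K_0\|_\HS\leq C'\eps^{1/4}$. Hence $U_0\xi^{\rm in}=W(\sqrt N\phi_0)(\xi^{\rm in}+\xi')$, where $\|(\cN+1)\xi'\|\leq C''\eps^{1/4}+o(1)$ and $C''$ does not depend on $\eps$. By Lemma \ref{project} we can fix $\eps$ so that $\limsup\|\Psi_0-\Psi^M_0\|\leq2\gamma/3$. Note that $\Psi_0^M$ does not depend on $M$.

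Let $\Psi'_t$ solve (\ref{schr}) with initial value $\Psi^M_0$. By unitarity it remains to compare $\Psi'_t$ and $\Psi^M_t$. Let $\Phi$, $\zeta$ and $X$ be as in Lemma \ref{exact}. Then $\jb{\Phi_t,\Psi_t^M}=\jb{\zeta,\xi}$, and
\[
-i\frac d{dt}\jb{\zeta,\xi}=\jb{\zeta,\cR\xi}+\jb{\zeta,\one_{\cN>M}(\tfrac12B^*D+Q)\xi}.
\]
Integrate in time, letting each $B^*$ act on $\zeta$. The first term contributes $o(1)X$ by Lemma \ref{generator} (b), Lemma \ref{exact} and (\ref{truncated}). The second contributes at most $CM^CX\sup_t\|\one_{\cN\geq M-2}\xi\|$. By Corollary \ref{moments}, for every $r$,
\begin{equation}\label{weak}
|\jb{\Phi_t,\Psi^M_t-\Psi'_t}|\leq X\big(C_rM^{-r}+o(1)\big),
\end{equation}
uniformly in $t$ and $\Phi$.

Lemmas \ref{generator} and \ref{project} and the bound (\ref{truncated}) give
\[
\|\Psi^M_s\|+N^{-1}\|(H_s-\lambda_s-\lambda'_s)\Psi^M_s\|\leq CM^C\qquad(0\le s\le T).
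\]
So (\ref{weak}) applies with $X=CM^C$ both to $\Phi=\Psi'$ and to the solution with $\Phi_t=\Psi^M_t$. Subtracting the two scalar products gives
\[
\sup_t\|\Psi^M_t-\Psi'_t\|^2\leq C_rM^{C-r}+o(1).
\]
Choose $r>C$ and then $M$ large.
\end{proof}

\subsection{Convergence of the reduced density matrix}

Fix the parameters of Proposition \ref{norm}. Let $O$ be self-adjoint on $\hh$ with $\|O\|_\op\leq1$; it may depend on $N$ and $t$. In normal order, $U^*\dG(O)U$ consists of four terms:
\begin{itemize}
\item the constant $c_O=N\jb{\widetilde\phi,O\widetilde\phi}+\Tr(O\sh\sh^*)$;
\item a linear term with coefficients of norm at most $C\sqrt N\|O\widetilde\phi\|$;
\item a number conserving term bounded by $C\cN$;
\item a pair term whose kernel has norm at most $C\|O\sh\|_\HS$.
\end{itemize}
Since $\dG(O)$ commutes with $P_N$, Lemma \ref{project} gives
\begin{equation}\label{concentration}
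\|(\dG(O)-c_O)\Psi^M_t\|\leq CM^2\big(1+\sqrt N\|O\widetilde\phi\|+\|O\sh\|_\HS\big)\leq CM^2\sqrt N .
\end{equation}

By Lemma \ref{kernel} (a) and (b),
\[
\|\sh-K\|_\HS\leq C\|K\overline K\|_\HS\leq C\|K\chi_R\|_\HS+CR^{-1/4}\sqrt N
\]
for every $R$. So this norm is $o(\sqrt N)$, and uniformly in $O$
\[
c_O/N=\jb{\phi_t,O\phi_t}+N^{-1}\Tr(OKK^*)+o(1).
\]
Lemma \ref{kernel} (f) with $\chi=1$ shows that $|c_O|/N\leq1+o(1)$. Proposition \ref{norm} and (\ref{concentration}) now give
\[
\limsup_{N\to\infty}\ \sup_{t,O}\big\|\big(N^{-1}\dG(O)-\jb{\phi_t,O\phi_t}-N^{-1}\Tr(OKK^*)\big)\Psi_t\big\|\leq2\gamma .
\]
Here $\gamma$ is arbitrary. Taking $O$ of rank one and using $\|K\|_\op\leq C$ proves (a). Lemma \ref{kernel} (f) proves (b).

For (c), take first $O=\pi_t$. Then $c_O-N\|\phi_t\|^2$ is bounded. Next take $O=(1-\pi_t)\one_{|x|\leq r}(1-\pi_t)$. Then $\|O\widetilde\phi\|\leq CN^{-2}$, and $c_O$ and $\|O\sh\|_\HS$ are bounded by Lemma \ref{kernel} (a) and (c). By (\ref{concentration}), both observables in (c) have bounded second moments in $\Psi^M_t$. Chebyshev's inequality and Proposition \ref{norm} give tightness in $\Psi_t$. \qed

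\section{Appendix}

We still have to prove Lemmas \ref{invert} and \ref{kernel}.

\begin{proof}[Proof of Lemma \ref{invert}]
The explicit kernel shows that $\sqrt VR_0(\omega)\sqrt V$ is a continuous family of Hilbert-Schmidt operators. Its operator norm tends to zero as $|\omega|\to\infty$, by the high energy bound $\|\jb x^{-1}(-\Delta-z)^{-1}\jb x^{-1}\|_\op\leq C|z|^{-1/2}$ of \cite{Ag}. By the Fredholm alternative it suffices to prove injectivity.

Let $\psi+\sqrt VR_0(\omega)\sqrt V\psi=0$ and put $u=-R_0(\omega)\sqrt V\psi$. Then $\sqrt Vu=\psi$ and $(H^{\rm rel}-\omega)u=0$, where $H^{\rm rel}=-2\Delta+E\otimes1+1\otimes E+V$. If $\Im\omega>0$, then $u\in H^2$, and so $u=0$.

Let $\omega$ be real. Then $\Im\jb{\sqrt V\psi,R_0(\omega)\sqrt V\psi}=0$. Hence, in each channel with $E_\sigma<\omega$, the Fourier transform of $\sqrt V\psi$ vanishes on the sphere $2k^2=\omega-E_\sigma$. So the leading term of $u$ at infinity vanishes in these channels. It follows that $u=O(|x|^{-1})$ and $\nabla u=O(|x|^{-2})$ in all channels.

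Let $u_R$ be $u$ times a smooth cutoff at radius $R$, and let $\cM$ be as in Lemma \ref{morawetz} with $\Theta=\jb x$. Then $\|\cM u_R\|=O(1)$ and $\|(H^{\rm rel}-\omega)u_R\|=O(R^{-3/2})$. The computation leading to (\ref{positive}) gives
\[
15\|\jb x^{-7/2}u_R\|^2\leq2\Im\jb{\cM u_R,(H^{\rm rel}-\omega)u_R}\to0\qquad(R\to\infty).
\]
So $u=0$ and $\psi=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{kernel}]
We treat one channel $\sigma$ at a time. Put $u_s=\theta(s/t_\sigma)\phi_s^2$. The exponent $\ell$ may be taken arbitrarily large.

\emph{Momentum space: (a), (b) and (f).} Let $P=p_1+p_2$, $k=\frac12(p_1-p_2)$ and $\omega=2k^2+\frac12P^2+N^2E_\sigma$. Then
\begin{equation}\label{Khat}
\widehat K_t(p_1,p_2)=-i\,\widehat\tau_\sigma(k/N)\int_{-\infty}^te^{-i(t-s)\omega}\,\widehat u_s(P)\,ds .
\end{equation}
The function $\widehat\tau_\sigma$ and all its derivatives are bounded. Estimating directly, or after one integration by parts, we get
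\[
|\widehat K_t|\leq C\jb P^{-\ell}\jb\omega^{-1},\qquad|\partial_t\widehat K_t|\leq C\jb P^{-\ell}\jb{\omega/N}^{-1},\qquad|\widehat K_0|\leq C'\jb P^{-\ell}\,t_\sigma\jb{t_\sigma\omega}^{-1}.
\]
For the second bound, note that $\dot K$ is given by (\ref{Khat}) with $\dot u$ in place of $u$. For every $\lambda>0$, uniformly in $P$,
\[
\int\jb{\omega/\lambda}^{-2}d^3k\leq C'\big(\lambda Nk_\sigma+\lambda^{3/2}\big).
\]
This gives the Hilbert-Schmidt bounds in (a). Schur's test gives the operator bounds.

For (b), fix $p_2$ with $|p_2|\geq R$. On $|P|\leq R/2$, the derivative of $\omega=|P-p_2|^2+p_2^2+N^2E_\sigma$ with respect to $P$ in the direction of $p_2$ has modulus at least $R$. Hence $\int\jb P^{-\ell}\jb\omega^{-1}dP\leq CR^{-1/2}$, and Schur's test gives the first claim. Along any sequence with $N\to\infty$ and $t$ convergent, (\ref{Khat}) converges pointwise; the limit is zero if $E_\sigma\neq0$. Dominated convergence on $|p_2|\leq R$ gives the precompactness.

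In (f), channels that are not open contribute $O(1/N)$. In an open channel write $k=|k|\mathbf n$, so that $d^3k=\frac14|k|\,d\omega\,d\mathbf n$. For fixed $\omega$ and $P$ we have $|k|/N\to k_\sigma$, and always $|k|/N\leq C\jb\omega^{1/2}$. By dominated convergence, the contribution of the channel tends to
\[
\frac{k_\sigma}{4(2\pi)^6}\,|8\pi\sa_\sigma|^2\int_{S^2}\chi(k_\sigma\mathbf n)\,d\mathbf n\iint\Big|\int_0^te^{is\omega}\,\widehat{\phi_s^2}(P)\,ds\Big|^2d\omega\,dP ,
\]
uniformly in $t$. By Plancherel's theorem the double integral equals $(2\pi)^4\int_0^t\!\int|\phi_s|^4$. This gives (\ref{halo}).

\emph{Phase space: (c) and (d).} Let $\kappa(x,q)=\int K(x,y)e^{iq(y-x)}dy$ be the symbol of $K$, and put $\Omega=2q^2+N^2E_\sigma$. From (\ref{Khat}),
\begin{gather*}
\kappa(x,q)=-i\int_{-\infty}^t\theta(s/t_\sigma)\,e^{-i(t-s)\Omega}\,\psi_s\big(x-2(t-s)q\big)\,ds,\\
\psi_s=e^{i(t-s)\Delta}\,\widehat\tau_\sigma\big((q+p/2)/N\big)\phi_s^2 .
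\end{gather*}
The functions $\psi_s$ and $\partial_s\psi_s$ lie in a bounded subset of $\mathcal S$. Let $d(x,q)$ be the distance from $x$ to the ray $\R_+q$. Direct integration gives $|\kappa|\leq C\jb q^{-1}\jb d^{-\ell}$. One integration by parts gives $|\kappa|\leq C|\Omega|^{-1}\jb d^{-\ell}$. The same bounds hold for $\nabla_x\kappa$. Since $|\Omega|\geq2|q|\,\big||q|-Nk_\sigma\big|$, we obtain
\begin{equation}\label{symbol}
|\kappa(x,q)|+|\nabla_x\kappa(x,q)|\leq\frac{C\jb{d(x,q)}^{-\ell}}{|q|\,\jb{|q|-Nk_\sigma}} .
\end{equation}
The integral of $\jb d^{-2\ell}$ over the directions of $q$ is at most $C\jb x^{-2}$. So for every measurable $\mathcal I\subset\R_+$,
\[
\int_{|q|\in\mathcal I}\big(|\kappa|^2+|\nabla_x\kappa|^2\big)\,dq\leq C\jb x^{-2}\int_{\mathcal I}\jb{r-Nk_\sigma}^{-2}dr .
\]
The symbol of $[p,K]$ is $-i\nabla_x\kappa$. By Plancherel's theorem we get the bound on $\rho$ and the first two bounds in (d). The third follows from (\ref{symbol}), since $|q|\geq cN$ on the support of the symbol of $K^R$.

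The kernel $\dot K$ obeys the same estimates, except for the part in which the derivative falls on $\theta(Ns/\eps)$. That part comes from times $s\leq0$. Direct integration and one integration by parts bound its symbol by
\[
C\min\Big\{1,\frac{N+|q|}{|\Omega|}\Big\}\sup_{t'\geq t}\jb{x-2t'q}^{-4}\leq C\jb{|q|-Nk_\sigma}^{-1}\jb x^4\jb{tq}^{-4}.
\]
After multiplication by $\jb x^{-6}$, its squared Hilbert-Schmidt norm is at most
\[
C\int_0^\infty r^2\jb{r-Nk_\sigma}^{-2}\jb{tr}^{-8}dr\leq C\big(t^{-1}+N^2\jb{Nt}^{-8}\big).
\]
The square root of the right side has a bounded integral over $[0,T]$. This proves (c).

\emph{The microscopic structure: (e).} Use the coordinates $X=\frac12(x+y)$ and $r=x-y$, and put $h^{\rm rel}=-2\Delta_r+N^2E_\sigma$. Then
\[
vK_t=\sum_\sigma\int_0^\infty\Xi_\sigma(s)\otimes e^{is\Delta_X/2}u_{t-s}\,ds,\qquad\Xi_\sigma(s)=-iv\,e^{-ish^{\rm rel}}N^3\tau_\sigma(N\cdot),
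\]
where $\tau_\sigma$ is regarded as a vector in channel $\sigma$. By (\ref{vnorm}) and the dispersive estimate, $\|\Xi_\sigma(s)\|\leq CN^{-1/2}s^{-3/2}$. By the definition of $f$,
\[
\sum_\sigma\int_0^\infty\Xi_\sigma(s)\,ds=-Nv\,(R_0(0)\tau)(N\cdot)=Nv\big(f(N\cdot)-e_{00}\big).
\]
Furthermore
\[
\|e^{is\Delta/2}u_{t-s}-\phi_t^2\|\leq C\min\{1,s\}+C\one_{s>t}\min\{1,Ns\}.
\]
Integrating against $N^{-1/2}s^{-3/2}$, we see that $vK_t$ differs from $\beta_t-Nv\,e_{00}\phi_t(X)^2$ by at most $C(1+Nt)^{-1/2}$. Finally, $Nv\,e_{00}(\phi_t(x)\phi_t(y)-\phi_t(X)^2)$ has norm $O(N^{-1/2})$ by Taylor's formula and (\ref{vnorm}). This proves (e).
\end{proof}

\end{document}
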